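\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\calM}{\mathcal M}
\newcommand{\calB}{\mathcal B}
\newcommand{\calH}{\mathcal H}
\newcommand{\calI}{\mathcal I}
\newcommand{\calO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\sfl}{\mathrm{sf}}
\newcommand{\sK}{\mathrm{sK}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\del}{\partial}
\newcommand{\delb}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
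\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Asymptotics of the Hitchin metric up to the discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the $L^2$ metric on the moduli space of $G$-Higgs bundles with the semiflat metric on the entire regular part of the Hitchin system, for any simply connected complex semisimple group $G$. The known comparisons hold along rays and degenerate at the discriminant. Our main result is that the two metrics agree everywhere up to a factor $(1+d^{-2})^{C}$, where $d$ is the special K\"ahler distance to the discriminant and $C$ depends only on $G$ and the genus. For large $d$ their difference is $\calO(d^{-2}e^{-(1-\eps)M})$, with the same uniformity, where $M$ is the exact rate of decay along the ray through the given point. The factor $d^{-2}$ is optimal already for $\SL(2,\C)$.
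\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the large scale geometry of Hitchin's hyperk\"ahler metric $g_{L^2}$ on the moduli space $\calM$ of polystable $G$-Higgs bundles over a compact Riemann surface $X$ of genus at least two. Here $G$ is any simply connected complex semisimple group. Off the discriminant locus $\Lambda$, the Hitchin fibration $\pi:\calM\to\calB$ restricts to a family of abelian varieties $\calM'\to\calB'=\calB\setminus\Lambda$. This integrable system determines a special K\"ahler metric $g_{\sK}$ on $\calB'$ and a semiflat hyperk\"ahler metric $g_{\sfl}$ on $\calM'$. Multiplying the Higgs field by $t>0$ moves a point $u\in\calB'$ along a ray, which we write as $tu$. Gaiotto, Moore and Neitzke \cite{gmn} predicted that $g_{L^2}-g_{\sfl}$ decays exponentially along each ray, at a rate given by a period of the integrable system.

For $G=\SL(2,\C)$, Mazzeo, Swoboda, Wei{\ss} and Witt \cite[Theorem 1.2]{msww} expanded this difference in powers of $t$, with a remainder $\calO(e^{-\beta t})$ whose rate is uniform on closed sectors avoiding $\Lambda$. Dumas and Neitzke \cite{dn} showed that the powers cancel along the Hitchin section. Exponential decay for vector bundles of any rank was obtained by Fredrickson \cite{fr} for simply branched spectral curves, and by Mochizuki \cite{mo1,mo3} for all smooth spectral curves. In rank two, Mochizuki \cite{mo2} reached the predicted exponent up to a term which pairs horizontal with vertical vectors. The predicted rate is also known for the four-punctured sphere \cite{fmsw}. In all of these results the constants degenerate as the ray approaches $\Lambda$. Near $\Lambda$ there is work in rank two on the singularities of $g_{\sK}$ \cite{hwx}, and on the Hitchin metric along subintegrable systems \cite{hhl}.

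Our goal is a comparison which needs no sector. Let $d(u)$ be the supremum of the radii of the compact $g_{\sK}$-balls about $u$; this is the distance from $u$ to $\Lambda$. Let $D(u)$ be the $g_{\sfl}$-diameter of the torus $\calM_u=\pi^{-1}(u)$. Thus $d(tu)=t\,d(u)$ and $D(tu)=D(u)$. Norms and covariant derivatives of tensors refer to $g_{\sfl}$ unless we say otherwise. There are two main results.

\begin{theorem}\label{thmA}
There are positive constants $c$, $C$, $C_k$ and $d_0$, depending only on $G$, the genus of $X$ and (for $C_k$) on $k$, with the following properties.
\begin{enumerate}[(i)]
\item At every point of $\calM'$,
\[
(1+d^{-2})^{-C}g_{\sfl}\le g_{L^2}\le(1+d^{-2})^{C}g_{\sfl}.
\]
\item At every point with $d\ge d_0$, and for every $k\ge0$,
\[
|\nabla^k(g_{L^2}-g_{\sfl})|\le C_k\,d^{-2-k}e^{-c\,d/D}.
\]
\end{enumerate}
\end{theorem}

On a closed sector, $d$ is comparable to $t$ and $D$ is bounded, so (ii) contains the exponential decay along rays, for every $G$. The main point is that the approximation holds outside a tube of bounded width around $\Lambda$, through all of its strata, and uniformly in the complex structure of $X$.

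The second result supplies the best exponent. A character $e^{i\theta_\gamma}$ of the torus $\calM_u$ has a period $Z_\gamma$ and a norm $\|\gamma\|=|d\theta_\gamma|$, see \S\ref{ss:sf}. Put $\sigma=\min_{\gamma\ne0}\|\gamma\|$, and define $\varrho$ in the same way as $d$, but using the metric $\sigma^2g_{\sK}$.

\begin{theorem}\label{thmB}
There is a locally Lipschitz function $M:\calB'\to(0,\infty)$, with $M(tu)=tM(u)$, such that the following hold.
\begin{enumerate}[(i)]
\item For each $u\in\calB'$ we have $M(u)=|Z_\gamma(u)|$ for some $\gamma$, and $M(u)\ge\varrho(u)$. As $t\to\infty$,
\[
\sup_{\calM_{tu}}|g_{L^2}-g_{\sfl}|\asymp t^{-1/2}e^{-tM(u)}.
\]
\item For each $\eps>0$ there is a constant $C_\eps$, depending only on $\eps$, $G$ and the genus, such that
\[
|g_{L^2}-g_{\sfl}|\le C_\eps\,d^{-2}e^{-(1-\eps)M}\qquad\text{wherever }d\ge C_\eps .
\]
\end{enumerate}
\end{theorem}

By (i), the exponent $M$ in (ii) cannot be increased on any ray. Replacing it by $\varrho$ gives a bound which involves only semiflat data. The dependence on $d$ is also of the right form at both ends of the range.

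\begin{proposition}\label{sharp}
Fix $X$.
\begin{enumerate}[(i)]
\item For every $G$ there are nonzero tangent vectors $V$, at points with $d\to0$, for which $g_{L^2}(V,V)/g_{\sfl}(V,V)=\calO(d^2)$.
\item For $G=\SL(2,\C)$ there is a sequence of points with $d\to\infty$ along which $d^2|g_{L^2}-g_{\sfl}|$ is bounded away from zero.
\end{enumerate}
\end{proposition}

\begin{remark}
It is expected that $M$ is the mass of the lightest finite web, see \cite[\S1.5]{dn}. We do not prove this. For $\SL(2,\C)$ we show, using \cite{mo2}, that $M(q)$ is at least four times the length of the shortest saddle connection of $q$. We make no attempt to optimize the exponent $C$ in Theorem~\ref{thmA}(i), and we do not treat topologically nontrivial bundles.
\end{remark}

The proofs use no gluing construction. The energy $\|\Phi\|^2$ differs from the special K\"ahler potential by a bounded amount, and this difference governs the change of $g_{L^2}-g_{\sfl}$ along rays. A bounded potential on a ball of radius $d$ should have Hessian of size $d^{-2}$, and an iteration inward from infinity shows that it does.

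Several ideas are borrowed. The passage from potentials to metrics rests on Savin's theorem \cite{sa}, which Y.~Li \cite{li} used in this way to compare Calabi--Yau and semiflat metrics. The dilation of the fibers and the $\del\delb$-lemma on a torus fibration come from Gross, Tosatti and Zhang \cite{gtz}. The improvement of an arbitrary exponential rate to a Bessel function, by means of the circle action, appears in real dimension four in \cite{fmsw}.

Section 2 fixes notation and constructs coordinates at the scale $d$. The two estimates which we need from gauge theory are proved in \S3, and Theorem~\ref{thmA} follows in \S4. We study a single ray in \S5 and prove Theorem~\ref{thmB} in \S6. The last section treats $\SL(2,\C)$. Unless stated otherwise, constants $c,C$ depend only on $G$ and the genus.

\section{Preliminaries on the Hitchin system}

\subsection{The moduli space of Higgs bundles}
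A polystable Higgs bundle $(P,\Phi)$ has a harmonic metric $h$, for which $F_h+[\Phi\wedge\Phi^*]=0$. We measure $\ad P$-valued forms using $h$ and the Killing form, and call
\[
\mu=\|\Phi\|^2=i\int_X\Tr(\ad\Phi\wedge\ad\Phi^*)
\]
the energy. By the smooth locus of $\calM$ we mean the set of stable Higgs bundles whose automorphism group is the center of $G$. A tangent vector there is a Dolbeault class of pairs $(\alpha,\dot\Phi)$, and its squared length for $g_{L^2}$ is the minimum of $\|\alpha\|^2+\|\dot\Phi\|^2$ over the class. Let $\omega=\omega_I$ be the K\"ahler form and $\Omega=\omega_J+i\omega_K$ the holomorphic symplectic form.

Put $m_s(P,\Phi)=(P,s\Phi)$ for $s\in\C^\times$, and let $R$ be the generator of the action of $\R^+$. We use the convention $dd^c=\frac i2\del\delb$. The unit circle acts isometrically, with moment map $-\mu/2$ \cite{hi87a}, and
\begin{equation}\label{flow}
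m_s^*\Omega=s\Omega,\qquad \iota_R\omega=\tfrac i2(\delb\mu-\del\mu),\qquad \mathcal L_R\omega=2\,dd^c\mu .
\end{equation}

Let $n=\dim_\C\calB$. We define $\calB'$ to be the set of all $u$ such that $\calM_u$ lies in the smooth locus and $\pi$ is a submersion along it. The following facts are standard.
\begin{enumerate}[(a)]
\item The map $\pi$ is proper. The set $\calB'$ is Zariski open and $\C^\times$-invariant, omits $0$, and contains every $u$ with smooth cameral curve. The fibers over $\calB'$ are connected and Lagrangian for $\Omega$ \cite{hi87b,fa,dp}.
\item The Hitchin section $\calH:\calB\to\calM$ is holomorphic, Lagrangian and $\C^\times$-equivariant, and takes values in the smooth locus. There is an involution $\vartheta$ of $G$, associated with the split real form, such that $\mathsf j(P,\Phi)=(\vartheta P,-\vartheta\Phi)$ preserves each fiber of $\pi$ and fixes $\calH(\calB)$ pointwise \cite[\S\S5--7]{hi92}.
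\end{enumerate}
The map $\mathsf j$ is a holomorphic isometry, and $\mathsf j^*\Omega=-\Omega$. It therefore reverses the Hamiltonian flows of functions on $\calB$. Hence it acts on each torus $\calM_u$ as inversion about $\calH(u)$.

\subsection{The semiflat metric}\label{ss:sf}
We recall the construction of \cite{freed} in coordinates. The Hamiltonian flows starting from $\calH$ identify $\calM'$ with $T^*\calB'/\Gamma$. Here $\Gamma$ is a local system of lattices of closed holomorphic $1$-forms, which are homogeneous of degree one by \eqref{flow}. The class of $\omega$ on the fibers is a flat symplectic form on $\Gamma\otimes\R$.

On the universal cover of $\calB'$ choose a real symplectic basis $da_j,da_j^D$ of $\Gamma\otimes\R$, with $a_j$ and $a_j^D$ homogeneous of degree one. By the Riemann relations, $a$ is a local coordinate system at every point, and $da^D=\tau\,da$ with $\tau$ symmetric and $T=\Im\tau>0$. Write a covector as $\sum z_j\,da_j$, where $z=x+\tau y$ with $x,y\in\R^n$. Then $\Omega=\sum da_j\wedge dz_j$ and $m_s(a,z)=(sa,z)$. Set
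\begin{gather*}
\mu_{\sfl}=\bar a^\top Ta,\qquad \omega_{\sK}=dd^c\mu_{\sfl}=\tfrac i2\sum T_{jk}\,da_j\wedge d\bar a_k,\\
\omega_{\fib}=dd^c(2y^\top Ty)=\sum dx_j\wedge dy_j,\qquad \omega_{\sfl}=\omega_{\sK}+\omega_{\fib}.
\end{gather*}
The pair $(\omega_{\sfl},\Omega)$ is hyperk\"ahler and defines $g_{\sfl}$. The identities \eqref{flow} hold for $\omega_{\sfl}$ and $\mu_{\sfl}$ as well. Our object of study is
\[
\eta=\omega-\omega_{\sfl}.
\]

A section on which $x$ and $y$ are constant is called flat. Translation by a flat section is holomorphic, preserves $\Omega$ and $\omega_{\sfl}$, and commutes with $m_s$. It also preserves the coframe $da$, $\delta z=dx+\tau\,dy$, which we call the invariant coframe. In this coframe $\Omega=\sum da_j\wedge\delta z_j$, and $\omega_{\sfl}$ has the Hermitian matrix $\diag(T,T^{-1})$.

In any coframe in which $\Omega$ has this standard form, the Hermitian matrix $H$ of a compatible hyperk\"ahler metric is symplectic. In particular $\det H=1$. If
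\[
H=\begin{pmatrix}A&B\\B^*&F\end{pmatrix},
\]
with $F$ the fiber block, then the upper left block of $H^{-1}$ is $F^\top$. Equivalently,
\begin{equation}\label{HK}
A=(F^\top)^{-1}+BF^{-1}B^* .
\end{equation}
We shall also use that the K\"ahler form of such a metric satisfies $\omega^2\wedge\Omega^{n-1}=c_n\Omega^n\wedge\bar\Omega$ for a universal constant $c_n$, as one checks in a standard frame.

A charge $\gamma$ is a character $e^{i\theta_\gamma}$ of the fibers, with $\theta_\gamma=p\cdot x+p'\cdot y$. Its period is $Z_\gamma=p'\cdot a-p\cdot a^D$. Differentiating $y=T^{-1}\Im z$ and $x=\Re z-(\Re\tau)y$ gives
\begin{equation}\label{theta}
\del_{\bar z}\theta_\gamma=\tfrac i2\,T^{-1}\del_aZ_\gamma .
\end{equation}
Hence $\|\gamma\|=|d\theta_\gamma|$ equals the operator norm of $dZ_\gamma$. A nontrivial character takes both values $\pm1$, so $\sigma\ge\pi/D$. We write $f_\gamma$ for the Fourier coefficients of $f$ along the fibers. For tensors these are taken in the invariant coframe.

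\subsection{Coordinates at the scale $d$}
The next lemma is a quantitative relative of Lu's theorem \cite{lu} that complete special K\"ahler manifolds are flat. Note that $d(u)\le\mu_{\sfl}(u)^{1/2}<\infty$, since the right side is the length of the ray from $u$ to $0$.

\begin{lemma}\label{chart}
Let $u\in\calB'$ and $d=d(u)$, and choose the symplectic basis so that $\tau(u)=i\,\mathrm{Id}$. Then $a$ has a holomorphic inverse through $u$ on the ball $|a-a(u)|<d/3$. On $U=\{|a-a(u)|<d/6\}$,
\[
\tfrac13\le T\le3,\qquad|\del^k\tau|\le C^{k+1}k!\,d^{-k},\qquad \tfrac12d\le d(\cdot)\le2d,\qquad D(\cdot)\le CD(u).
\]
\end{lemma}

\begin{proof}
Let $r$ be the supremum of the radii for which all segments issuing from $a(u)$ lift to paths issuing from $u$. The lifts define a holomorphic inverse on the ball of radius $r$. Suppose that $r<d/3$. For real $\xi$ the function $\xi^\top T\xi$ is positive and pluriharmonic. Harnack's inequality on complex lines gives, at distance $\rho$ from the center,
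\[
\frac{r-\rho}{r+\rho}\le T\le\frac{r+\rho}{r-\rho}.
\]
A lifted radius thus has length at most $\int_0^r\big(\frac{r+\rho}{r-\rho}\big)^{1/2}d\rho=(1+\frac\pi2)r<d$. It stays in a compact set, and so extends to its endpoint. The set of segments which lift is open, so $r$ was not maximal. Hence $r\ge d/3$.

The same inequality on the ball of radius $d/3$ bounds $T$ on $U$. Carath\'eodory's inequality for $\xi^\top\tau\xi$ and Cauchy's estimates bound $\tau$ and its derivatives. The bounds for $d(\cdot)$ and $D(\cdot)$ follow.
\end{proof}

We regard $U$ as a parameter space for points of $\calB'$; it need not be embedded. Taking any flat section over $U$ as origin, we obtain a local biholomorphism $\Psi:U\times\C^n\to\calM'$. For $s\ge1$ define
\[
\Psi_s(a,z)=m_s\Psi(a,sz),\qquad \eta_s=s^{-2}\Psi_s^*\eta .
\]
Every point over $sv$, with $v\in U$, equals $\Psi_s(a(v),0)$ for a suitable flat section. The forms $s^{-2}\Psi_s^*\Omega=\sum da_j\wedge dz_j$ and $\omega_0=s^{-2}\Psi_s^*\omega_{\sfl}$ depend neither on $s$ nor on that section. Thus $\omega_0+\eta_s$ is hyperk\"ahler for the standard $\Omega$, and $|\eta_s|_{\omega_0}=|\eta|\circ\Psi_s$. On $U\times\{|z|<d/6\}$ the matrix $H_0$ of $\omega_0$ in the coordinates $(a,z)$ satisfies
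\begin{equation}\label{H0}
C^{-1}\le H_0\le C,\qquad|\del^kH_0|\le C^{k+1}k!\,d^{-k}.
\end{equation}

The following is a symmetric form of \cite[Proposition 3.1]{gtz}.

\begin{lemma}\label{ddbar}
On $\calM'|_U$ we have $\eta=dd^cf_U$ for a smooth real function $f_U$. In particular, the zeroth Fourier coefficients of $B$ and of $F-T^{-1}$ vanish.
\end{lemma}

\begin{proof}
The form $\eta$ is $\mathsf j$-invariant and is exact on a fiber. Hence $\eta=d\alpha$ with $\alpha$ real and $\mathsf j$-invariant. The form $\alpha^{0,1}$ is $\delb$-closed. Since $U$ is Stein, its class lies in $H^1(\calM'|_U,\calO)=H^0(U,R^1\pi_*\calO)$, on which $\mathsf j$ acts by $-1$. So $\alpha^{0,1}=\delb f$ and $\eta=\del\delb(f-\bar f)$. The average of $\eta$ over flat translations is $dd^c$ of a function on $U$, which gives the last statement.
\end{proof}

\section{Two estimates from gauge theory}

In this section $N=\dim G$, and $E=\ad P$ is regarded as a harmonic Higgs bundle of rank $N$ and degree zero.

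\subsection{The energy}
Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $\Phi$ on $E$, which are multivalued $1$-forms, and put $\mu_0=i\int_X\sum\lambda_j\wedge\bar\lambda_j$. This is a continuous function on $\calB$, and $\mu_0(su)=|s|^2\mu_0(u)$. On the $\SL(2,\C)$ Hitchin section the next inequality is a familiar one for harmonic maps, cf.\ \cite{wo,mi}.

\begin{proposition}\label{energy}
On $\calM$ we have $0\le\mu-\mu_0\le C_0:=2\pi N^3\deg K_X$.
\end{proposition}

\begin{proof}
Pull everything back to a connected branched cover, of degree $k$ say, on which the $\lambda_j$ are single valued. The pulled back metric is still harmonic. For a $\Phi$-invariant subbundle $S$ with orthogonal projection $\Pi$, the Chern--Weil formula \cite[Lemma 3.2]{si} reads
\[
2\pi\deg S=-\|\delb\Pi\|^2-\|[\Phi,\Pi]\|^2 .
\]
In particular, invariant subsheaves have nonpositive degree.

Let $S_j$ be the kernel of $\prod_{i\le j}(\Phi-\lambda_i):E\to E\otimes K_X^j$, where $K_X$ now denotes its pullback, and let $\Pi_j$ be the projection onto $S_j$. Then $S_N=E$, and $\Phi$ acts on $S_j/S_{j-1}$ as the scalar $\lambda_j$. The map defining $S_j$ embeds $(E/S_j)\otimes K_X^{-j}$ in $E$ as an invariant subsheaf. Hence $-\deg S_j\le Njk\deg K_X$, the last degree being taken on $X$.

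In a unitary frame adapted to this flag, $\Phi$ is upper triangular with scalar diagonal blocks. Each entry above these blocks occurs in some $[\Phi,\Pi_j]$. Therefore
\[
0\le k(\mu-\mu_0)\le\sum_j\|[\Phi,\Pi_j]\|^2\le2\pi N^3k\deg K_X.\qedhere
\]
\end{proof}

We next identify $\mu_0$. For spectral covers this formula is well known, but the following argument needs no description of the fibers.

\begin{proposition}
On $\calB'$ we have $\mu_0=\mu_{\sfl}$.
\end{proposition}

\begin{proof}
By \eqref{flow} and Proposition~\ref{energy},
\[
m_s^*\omega=\omega+2\,dd^c\!\int_1^s\mu\circ m_r\,\frac{dr}r=\omega+dd^c\big((s^2-1)\mu_0+\calO(\log s)\big).
\]
By Lemma~\ref{ddbar}, the forms $s^{-2}\Psi_s^*\omega$ therefore have plurisubharmonic potentials which converge locally uniformly to $2y^\top Ty+\mu_0$. The operator $(dd^c\,\cdot)^2$ is weakly continuous under such limits \cite{bt}. With $\beta=dd^c\mu_0$ we obtain
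\[
(\omega_{\fib}+\beta)^2\wedge\Omega^{n-1}=c_n\Omega^n\wedge\bar\Omega=(\omega_{\fib}+\omega_{\sK})^2\wedge\Omega^{n-1}.
\]
The terms $\beta^2\wedge\Omega^{n-1}$ and $\omega_{\sK}^2\wedge\Omega^{n-1}$ contain $n+1$ factors $da_j$, and so vanish. Thus $\omega_{\fib}\wedge(\beta-\omega_{\sK})\wedge\Omega^{n-1}=0$. In the invariant coframe this says that $\sum_j(T^{-1})_{jk}(\beta-\omega_{\sK})_{j\bar l}=0$ for all $k,l$. Hence $\mu_0-\mu_{\sfl}$ is pluriharmonic. On each $\C^\times$-orbit it is a multiple of $|s|^2$, so it is zero.
\end{proof}

From now on $\psi=\mu-\mu_{\sfl}$, so that $0\le\psi\le C_0$. Subtracting the two versions of \eqref{flow} gives $\iota_R\eta=\frac i2(\delb\psi-\del\psi)$ and, for $s\ge1$,
\begin{equation}\label{etaflow}
m_s^*\eta=\eta+dd^c\psi_s,\qquad\psi_s=2\int_1^s\psi\circ m_r\,\frac{dr}r\in[0,\,2C_0\log s].
\end{equation}

\subsection{Variation of the metric along a ray}
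The second estimate is needed only for small $d$. It applies the maximum principle to partial sums of eigenvalues, in the spirit of \cite{dl}.

\begin{proposition}\label{harnack}
For $s\ge1$ we have $s^{1-N}g_{L^2}\le m_s^*g_{L^2}\le s^{N+1}g_{L^2}$ on $\calM'$.
\end{proposition}

\begin{proof}
Let $h_s$ be the harmonic metric of $(P,s\Phi)$, and let $\xi=\frac12h_s^{-1}s\del_sh_s$. The map $dm_s$ sends $(\alpha,\dot\Phi)$ to $(\alpha,s\dot\Phi)$, and $g_{L^2}$ is a quotient norm. So it suffices to show that the eigenvalues of $\xi$ on $E$ have modulus at most $(N-1)/2$.

We may assume that $s=1$. Write $\Phi=\phi\,d\zeta$ in a local coordinate. Differentiating the Hitchin equation gives the case $\eps=0$ of
\[
(\nabla_\zeta\nabla_{\bar\zeta}+\nabla_{\bar\zeta}\nabla_\zeta)\xi=[\phi,[\phi^*,\xi]]+[\phi^*,[\phi,\xi]]+2[\phi,\phi^*]+\eps\kappa\,\xi ,
\]
where $\kappa|d\zeta|^2$ is a conformal metric on $X$. By stability, the linear operator here is invertible on self-adjoint sections of $\ad P$ for every $\eps\ge0$. It is therefore enough to bound the solution for $\eps>0$.

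Let $\nu_1\ge\dots\ge\nu_N$ be its eigenvalues on $E$, and put
\[
b_k=\nu_1+\dots+\nu_k-\tfrac12k(N-k),\qquad\text{so that } b_0=b_N=0 .
\]
Suppose that the maximum of $b_k(p)$ over $k$ and $p\in X$ is positive. At a maximum, $0\le2b_k-b_{k-1}-b_{k+1}=\nu_k-\nu_{k+1}-1$. Diagonalize $\xi$ there, and let $\Pi=\diag(\pi_i)$ project onto the first $k$ eigenvectors. The trace of $\Pi$ times the right side of the equation is
\[
2\sum_{i,j}|\phi_{ij}|^2(\pi_i-\pi_j)(\nu_i-\nu_j+1)+\eps\kappa(\nu_1+\dots+\nu_k)>0 .
\]
On the other hand, extend $\Pi$ by radial parallel transport. Then $\Tr(\Pi\xi)\le\nu_1+\dots+\nu_k$ has a local maximum at $p$, so the trace of $\Pi$ times the left side is nonpositive. This contradiction shows that $b_1\le0$ and $b_{N-1}\le0$, which is the required bound.
\end{proof}

\section{Proof of Theorem \ref{thmA}}

\subsection{Local regularity}
We use the following case of Savin's theorem \cite[Theorem 1.1]{sa}. Let $\mathcal F(D^2f,x)$ be degenerate elliptic, with $\mathcal F(0,x)=0$. Suppose that it is $C^2$ and uniformly elliptic for $|D^2f|\le\delta_0$. Then every solution on the unit ball with sufficiently small supremum has $C^{2,\alpha}$ norm at most $\delta_0$ on the half ball. The threshold depends only on $\alpha$, $\delta_0$, the dimension, and the bounds for $\mathcal F$.

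\begin{lemma}\label{reg}
There is $\delta>0$ with the following property. Let $\BB_\rho\subset U\times\{|z|<d/6\}$ be a Euclidean ball of radius $\rho$. Suppose that $\eta_s=\eta'+dd^cf'$ on $\BB_\rho$, with $\eta'$ and $f'$ smooth and real, and that
\[
\lambda:=\sup|\eta'|+\rho^{-2}\sup|f'|\le\delta .
\]
Then $|\del^k\eta_s|\le C^{k+1}k!\,\rho^{-k}\lambda$ on $\BB_{\rho/4}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$. By \eqref{H0}, $H_0$ remains uniformly positive and uniformly real analytic. The form $\eta'$ is closed and of type $(1,1)$. The Poincar\'e lemma and the uniform estimate for $\delb$ on the ball \cite{hl} give $\eta_s=dd^cf$ with $\sup|f|\le C\lambda$.

Now $H_0+\del\delb f>0$ and $\det(H_0+\del\delb f)=1=\det H_0$. Replace the determinant by zero on matrices which are not positive semidefinite. The equation is then degenerate elliptic, and Savin's theorem makes $f$ small in $C^{2,\alpha}(\BB_{1/2})$. So $f$ solves a homogeneous linear uniformly elliptic equation with bounded $C^\alpha$ coefficients. Schauder estimates give $\|f\|_{C^{2,\alpha}(\BB_{1/3})}\le C\lambda$.

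Finally, $\hat f=f/\lambda$ solves $\lambda^{-1}\big(\det(H_0+\lambda\del\delb\hat f)-\det H_0\big)=0$. This equation is uniformly elliptic at $\hat f$, and is polynomial in the Hessian with uniformly analytic coefficients. The interior analyticity estimates \cite{fri,mor} depend only on these bounds and on $\|\hat f\|_{C^{2,\alpha}}$. They give the assertion.
\end{proof}

\subsection{Quadratic decay}
This is the main step. A direct use of \eqref{etaflow} loses a factor $s^2$ in the horizontal block, which is exactly what the decay $d^{-2}$ gains. The other two blocks lose at most a factor $s$, and they determine the horizontal block by \eqref{HK}.

\begin{proposition}\label{quad}
There are $d_0$ and $C$ such that $|\eta|\le Cd^{-2}$ wherever $d\ge d_0$.
\end{proposition}

\begin{proof}
Fix $u$ and use the coordinates of Lemma~\ref{chart}. Let $L\ge4$ be a constant to be chosen. For $k\ge0$ put
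\[
U_k=\Big\{|a-a(u)|\le(1-2^{-k-1})\frac d{12}\Big\},\qquad\rho_k=2^{-k-2}\frac d{12},
\]
so that the $\rho_k$-neighborhood of $U_k$ lies in $U_{k+1}$. Define
\[
E_k=\sup_{\pi^{-1}(L^kU_k)}|\eta|,\qquad\eps_k=(L^k\rho_k)^{-2}=48^2\,d^{-2}(4/L^2)^k .
\]

We first bound $E_k$ for large $k$. By Lemma~\ref{ddbar} and \eqref{etaflow}, $m_s^*\eta=dd^c(f_U+\psi_s)$. Thus, over compact subsets of $U$, the form $\eta_s$ has a potential of size $\calO(s^{-2}\log s)$, uniformly in the flat section. Lemma~\ref{reg} gives $E_k=\calO(kL^{-2k})$, with a constant which depends on $u$ and $L$. Hence
\begin{equation}\label{start}
E_k/\eps_k\to0\qquad\text{as }k\to\infty .
\end{equation}

Next we claim that there are constants $C_1\ge1$ and $\delta_1>0$, independent of $L$, such that
\begin{equation}\label{step}
\lambda_k:=L^2E_{k+1}+\eps_k\log L\le\delta_1\ \Longrightarrow\ E_k\le C_1\big(LE_{k+1}+\eps_kL^2\log L\big).
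\end{equation}
Let $s=L^k$. Write a given point over $sU_k$ as $\Psi_s(a,0)$, and consider the ball $\BB_{\rho_k}$ about $(a,0)$. With $J(a,z)=(a,z/L)$ we have $m_L\Psi_s=\Psi_{Ls}J$. So \eqref{etaflow} gives
\begin{equation}\label{split}
\eta_s=L^2J^*\eta_{Ls}-dd^c\big(s^{-2}\psi_L\circ\Psi_s\big).
\end{equation}
In the coordinates $(a,z)$, the horizontal, mixed and fiber blocks of $L^2J^*\eta_{Ls}$ are bounded by $CL^2E_{k+1}$, $CLE_{k+1}$ and $CE_{k+1}$, respectively. The potential in \eqref{split} is at most $2C_0s^{-2}\log L$. For $\delta_1$ small, Lemma~\ref{reg} yields
\[
|\eta_s|+\rho_k|\del\eta_s|\le C\lambda_k\qquad\text{on }\BB_{\rho_k/4},
\]
where $\del$ stands for all first derivatives.

Now average \eqref{split} against a mollifier of radius $\rho_k/4L$ centered at $(a,0)$. The average of $\eta_s$ differs from its value at the center by at most $C\lambda_k/L$. After two integrations by parts, the average of the last term is at most $C\eps_kL^2\log L$. At the center we therefore have
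\[
|B|+|F-T^{-1}|\le C\big(LE_{k+1}+\eps_kL^2\log L\big).
\]
Since $|\eta_s|\le C\delta_1$ is small, \eqref{HK} gives $|A-T|\le C(|B|+|F-T^{-1}|)$. This proves \eqref{step}.

Choose $L=8C_1$ and $C_2=2C_1L^2\log L$. Take $d_0$ so large that $d\ge d_0$ implies $(4C_2+\log L)\eps_0\le\delta_1$. If $E_{k+1}\le C_2\eps_{k+1}=4C_2\eps_k/L^2$, then \eqref{step} applies and gives
\[
E_k\le\frac{4C_1}LC_2\eps_k+\frac12C_2\eps_k=C_2\eps_k .
\]
By \eqref{start} this downward induction can be started. It ends with $E_0\le48^2C_2d^{-2}$.
\end{proof}

\subsection{Decay of the Fourier modes}
We enlarge $d_0$ as needed. By Proposition~\ref{quad} and Lemma~\ref{reg}, at the center of each chart $\Psi$,
\[
|\del^k\eta|\le C^{k+1}k!\,d^{-2-k}.
\]
Along the fiber, the change to the invariant coframe is affine in $y$, with slope $\calO(d^{-1})$. So the fiber derivatives of the components in that coframe obey the same bounds. Integrate by parts $k$ times in the direction of the gradient of $\theta_\gamma$, and optimize in $k$. This gives
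\begin{equation}\label{modes}
|\eta_\gamma|\le Cd^{-2}e^{-c\,d\|\gamma\|}\qquad(d\ge d_0).
\end{equation}

There are at most $(2j+1)^{2n}$ charges with $\|\gamma\|\le j\sigma$. If $d\sigma\ge1$, it follows that $\sum_{\gamma\ne0}|\eta_\gamma|\le Cd^{-2}e^{-cd\sigma}$. By Lemma~\ref{ddbar} this sum bounds $B$ and $F-T^{-1}$. By \eqref{HK} it then bounds $A-T$ as well. Thus
\[
|\eta|\le Cd^{-2}e^{-cd\sigma}\le Cd^{-2}e^{-cd/D},
\]
and for $d\sigma\le1$ this is already contained in Proposition~\ref{quad}. By Lemma~\ref{chart} the same bound, with other constants, holds throughout the chart. One more application of Lemma~\ref{reg}, together with \eqref{H0}, proves Theorem~\ref{thmA}(ii).

\subsection{Points near the discriminant}
We may assume that $\frac12g_{\sfl}\le g_{L^2}\le2g_{\sfl}$ where $d\ge d_0$. There (i) follows from (ii). If $d<d_0$, put $s=d_0/d$. We have $g_{\sfl}\le m_s^*g_{\sfl}\le s^2g_{\sfl}$, so Proposition~\ref{harnack} gives
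\[
\tfrac12s^{-N-1}g_{\sfl}\le g_{L^2}\le2s^{N+1}g_{\sfl}.
\]
This completes the proof of Theorem~\ref{thmA}. \qed

\begin{proof}[Proof of Proposition \ref{sharp}(i)]
Take $V=R$ at $\calH(tu)$ and let $t\to0$. All weights of the action on $\calB$ are at least two, and $\calH$ is a smooth map into the smooth locus. Hence $g_{L^2}(R,R)=\calO(t^4)$. On the other hand, $g_{\sfl}(R,R)=t^2\mu_{\sfl}(u)$ and $d=t\,d(u)$.
\end{proof}

\section{Asymptotics in the radial direction}

By Theorem~\ref{thmA}, $\eta$ and its derivatives decay exponentially along rays, locally uniformly. The same is true of $d\psi$, which is determined by $\iota_R\eta$. Hence $\psi\circ m_s$ converges as $s\to\infty$ to a constant $\psi_\infty\in[0,C_0]$. By \eqref{etaflow},
\begin{equation}\label{phi}
\eta=dd^c\varphi,\qquad\varphi=-2\int_1^\infty(\psi\circ m_s-\psi_\infty)\,\frac{ds}s,\qquad R\varphi=2(\psi-\psi_\infty).
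\end{equation}
The function $\varphi$ is smooth on $\calM'$ and invariant under the circle.

Define $M(u)\in(0,\infty]$ to be the supremum of those $\beta$ for which $\sup_{\calM_{tv}}|\eta|=\calO(e^{-\beta t})$, uniformly for $v$ in some neighborhood of $u$. This function is lower semicontinuous and homogeneous of degree one. We shall see in \S6 that it is finite.

We write $\tO(e^{-bt})$ for a quantity over $tv$ which is $\calO(e^{-b't})$ for every $b'<b$, uniformly for $v$ in a small closed ball. These implied constants may depend on the ball. All functions to which we apply this notation have derivatives of each order bounded by powers of $t$. By interpolation, such estimates may therefore be differentiated.

\begin{proposition}\label{ray}
Suppose that $M(u)<\infty$. There are a number $b>M(u)$, a finite nonempty set $\Sigma$ of nonzero charges, and constants $c_\gamma\ne0$, such that for $v$ near $u$
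\begin{equation}\label{bessel}
\varphi=\sum_{\gamma\in\Sigma}c_\gamma K_0\big(t|Z_\gamma(v)|\big)e^{i\theta_\gamma}+\tO(e^{-bt})\qquad\text{on }\calM_{tv}.
\end{equation}
Here $K_0$ is the modified Bessel function. Moreover,
\[
M(v)=\min_{\gamma\in\Sigma}|Z_\gamma(v)|,\qquad\text{and}\qquad|Z_\gamma(v)|\ge c\,d(v)\|\gamma\|\quad\text{for }\gamma\in\Sigma,
\]
with $c$ as in \eqref{modes}.
\end{proposition}

\begin{proof}
Choose $\beta$ with $\beta<M(u)<2\beta$, such that no $|Z_\gamma(u)|$ equals $\beta$ or $2\beta$. Put $b=2\beta$. Near $u$, both $\eta$ and $\varphi$ are $\tO(e^{-\beta t})$.

Flat sections are holomorphic, so in the invariant coframe the Fourier coefficients of $A-T$ are $\del_j\delb_k\varphi_\gamma$, with derivatives taken in $a$. By \eqref{theta}, those of $F-T^{-1}$ are
\begin{equation}\label{Fmode}
-\tfrac14\,(T^{-1}\overline{\del Z_\gamma})_j\,(T^{-1}\del Z_\gamma)_k\,\varphi_\gamma .
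\end{equation}
In particular $\|\gamma\|^2|\varphi_\gamma|\le C|\eta_\gamma|$. By \eqref{modes}, all but finitely many modes of $\varphi$ together contribute $\tO(e^{-bt})$.

Equation \eqref{HK} gives $A-T=-T(F-T^{-1})^\top T+\calO(|\eta|^2)$. Hence each remaining mode satisfies
\begin{equation}\label{lin}
\del_j\delb_k\varphi_\gamma-\tfrac14\,\del_jZ_\gamma\,\overline{\del_kZ_\gamma}\;\varphi_\gamma=\tO(e^{-bt}).
\end{equation}
Contract this with $a_j\bar a_k$ and use the circle invariance. For $\phi(t)=\varphi_\gamma(tv)$ and $\kappa=|Z_\gamma(v)|$ we obtain
\[
\phi''+t^{-1}\phi'-\kappa^2\phi=q,\qquad q=\tO(e^{-bt}).
\]
Shrink the ball so that $\kappa$ avoids $\beta$ and $b$ for each of these finitely many modes.

If $\kappa>b$, the maximum principle with barriers $e^{-b't}$ gives $\phi=\tO(e^{-bt})$. If $\kappa<b$, a particular solution is
\[
\phi_1(t)=\int_t^\infty\big(K_0(\kappa t)I_0(\kappa s)-I_0(\kappa t)K_0(\kappa s)\big)\,q(s)\,s\,ds .
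\]
The kernel is an entire function of $\kappa^2$, and $\phi_1$ is smooth in $v$ and is $\tO(e^{-bt})$. The difference $\phi-\phi_1$ solves the homogeneous equation and is $\tO(e^{-\beta t})$. It therefore vanishes if $\kappa<\beta$. If $\beta<\kappa<b$, it equals $c_\gamma(v)K_0(\kappa t)$, where $c_\gamma$ is smooth and locally constant on $\C^\times$-orbits.

The operator in \eqref{lin} annihilates $K_0(|Z_\gamma|)$. Apply it to $c_\gamma K_0(|Z_\gamma|)$ and contract with $a_j$. Since $a\cdot\del c_\gamma=0$, the result is
\[
\tfrac12|Z_\gamma|K_0'(|Z_\gamma|)\,\delb_kc_\gamma=\tO(e^{-bt}).
\]
As $\kappa<b$, this forces $\delb c_\gamma=0$. Contracting with $\bar a_k$ instead gives $\del c_\gamma=0$. This proves \eqref{bessel}.

If $\Sigma$ were empty we would have $M(u)\ge b$, contrary to the choice of $\beta$. The expansion shows that $M(v)\ge\min_\Sigma|Z_\gamma(v)|$, and \eqref{Fmode} gives the reverse inequality. Finally, compare \eqref{Fmode} with \eqref{modes} as $t\to\infty$ to obtain the lower bound for $|Z_\gamma|$.
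\end{proof}

\begin{corollary}\label{lip}
Either $M\equiv\infty$, or $M$ is finite everywhere. In the second case $M$ is locally Lipschitz, with $|\nabla\log M|\le C/d$, and Theorem~\ref{thmB}(i) holds.
\end{corollary}

\begin{proof}
The set $\{M<\infty\}$ is open by Proposition~\ref{ray}. On it $M$ is locally a finite minimum of functions $|Z_\gamma|$, and one which attains the minimum has slope $\|\gamma\|\le CM/d$. Thus $M$ stays bounded along any path of finite length in this set with an endpoint in $\calB'$. By lower semicontinuity the set is also closed. Since $\calB'$ is connected, this gives the dichotomy.

The two-sided asymptotics follow from \eqref{bessel}, \eqref{Fmode} and $K_0(r)\sim(\pi/2r)^{1/2}e^{-r}$.

Suppose finally that $M(u)<\lambda\varrho(u)$ with $\lambda<1$, and measure distances with $\sigma^2g_{\sK}$. The closed ball of radius $M(u)/\lambda$ about $u$ is compact. Since $M>0$, the function $M+\lambda\operatorname{dist}(u,\cdot)$ attains its minimum over this ball at an interior point $v$. Near $v$ we have $M\le|Z_\gamma|$ for some $\gamma\neq0$, with equality at $v$. But $|Z_\gamma|$ has slope $\|\gamma\|/\sigma\ge1>\lambda$ in this metric, so $v$ is not a minimum. Hence $M\ge\varrho$.
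\end{proof}

\section{Proof of Theorem \ref{thmB}}

The argument of \S5 is not uniform, because the number of relevant Fourier modes grows with $D/d$. We now treat all the modes at once, in the supremum norm.

\subsection{An exact equation along the rays}
Let $Y=\sum_j(T\bar a)_j\del_{z_j}$, and use Hermitian norms on $(1,0)$-vectors and forms. We have $\del\mu_{\sfl}=\sum_j(T\bar a)_j\,da_j$, and the upper left block of $H^{-1}$ is $F^\top$. Hence $|Y|^2_{L^2}=|\del\mu_{\sfl}|^2_{L^2}$, while $|Y|^2_{\sfl}=\mu_{\sfl}$.

By \eqref{flow}, $\langle\del f,\del\mu\rangle_{L^2}=\frac12Rf$ for every circle invariant $f$. Expanding $|\del\mu-\del\psi|^2_{L^2}$, we find that
\[
|Y|^2_{L^2}-|Y|^2_{\sfl}+\tfrac12R\psi=|\del\psi|^2_{L^2}.
\]
For a fixed $a$ and a fixed flat section, define a function on $\C^\times\times\C$ by
\[
f(w,\xi)=\varphi\big(m_w\Psi(a,\xi T\bar a)\big).
\]
It depends on $w$ only through $t=|w|$. By \eqref{phi} we have $\del_w\del_{\bar w}f=\frac12t^{-2}R\psi$ and $\del_\xi\del_{\bar\xi}f=t^{-2}(|Y|^2_{L^2}-|Y|^2_{\sfl})$. Therefore
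\begin{equation}\label{poisson}
\Delta_{\R^4}f=4t^{-2}|\del\psi|^2_{L^2},\qquad t\del_tf=2(\psi-\psi_\infty).
\end{equation}

The next lemma turns qualitative decay into a quantitative bound.

\begin{lemma}\label{linear}
Let $0<\kappa<1/12$. Let $f$ be a smooth bounded function of $(x,y)\in\R\times\R^3$, with $|\Delta f|\le Q\min(1,e^{-3x/2})$. Suppose that $\sup_y|f|=\calO(e^{-(1+3\kappa)x})$ as $x\to+\infty$, with an arbitrary implied constant. Then $|f|\le C_\kappa Qe^{-(1+\kappa)x}$ for $x\ge0$.
\end{lemma}

\begin{proof}
Let $\chi(k)$ be smooth on $\R^3$, equal to $1$ for $|k|\le1+\frac32\kappa$ and to $0$ for $|k|\ge1+2\kappa$. Consider the Fourier multipliers in $y$
\[
S_s=\chi(k)\frac{\sinh s|k|}{|k|}\quad(s\ge0),\qquad G_s=(1-\chi(k))\frac{e^{-|s||k|}}{2|k|}.
\]
The first is smooth and compactly supported, with derivatives of each order $\calO(e^{(1+5\kappa/2)s})$. The second is a symbol of order $-1$, with seminorms $\calO(e^{-(1+5\kappa/4)|s|})$. Both thus have integrable kernels, and their norms on $L^\infty(\R^3)$ obey these same bounds. We claim that
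\[
\chi f(x)=\int_x^\infty S_{s-x}\Delta f(s)\,ds,\qquad(1-\chi)f(x)=-\int_\R G_{x-s}\Delta f(s)\,ds ,
\]
where $\chi$ acts as a multiplier. The first identity follows by integrating by parts twice. The boundary terms at infinity vanish, because $f$ and, by the interior gradient estimate, $\del_xf$ decay at the rate $1+3\kappa$. In the second identity, the difference of the two sides is a bounded harmonic function which tends to zero as $x\to\infty$. Estimating the two integrals proves the lemma.
\end{proof}

\subsection{The uniform estimate}
Fix $0<\eps<1/4$. In this subsection constants may also depend on $\eps$. It suffices to consider the points $tu$ with $d(u)=1$, so that $d=t$.

By Corollary~\ref{lip} there is a radius $\rho=\rho(\eps)\le1/24$ such that $M\ge m:=(1-\eps)M(u)$ on the closed coordinate ball $V$ of radius $\rho$ about $u$. If $M\equiv\infty$, we let $m$ be an arbitrary positive number. Put
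\[
\Theta(t)=\sup_{\pi^{-1}(tV)}|\psi-\psi_\infty|\le C_0 .
\]
By compactness, $\Theta(t)=\calO(e^{-bt})$ for every $b<m$, but so far with no control of the constant.

We first bound the derivatives of $\psi$. The volume form has weight $2n$ under $m_s$, so \eqref{flow} gives $\Tr_\omega dd^c\mu=n=\Tr_{\omega_{\sfl}}\omega_{\sK}$. Hence
\[
\Tr_\omega dd^c\psi=\Tr_{\omega_{\sfl}}\omega_{\sK}-\Tr_\omega\omega_{\sK}.
\]
By Theorem~\ref{thmA}, for $t\ge2d_0$ this is an elliptic equation for $\psi\circ\Psi_t$ whose coefficients and right side are bounded in every $C^k$. Since $\psi$ is bounded, so are all derivatives of $\psi\circ\Psi_t$ on $V\times\{|z|\le\rho\}$. Interpolation on this set gives
\begin{equation}\label{interp}
t\,|d\psi|+t^2|dd^c\psi|\le C\,\Theta(t)^{1-\eps}\qquad\text{over }tV .
\end{equation}

Let $t_0\ge2d_0$ be a constant to be chosen, and put $\beta_*=(1-\eps)m$. The function
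\[
W(\beta)=\sup_{t\ge t_0}e^{\beta(t-t_0)}\Theta(t),\qquad0\le\beta\le\beta_*,
\]
is finite and continuous, and $W(0)\le C_0$. We claim that for $0<\beta\le\beta_*$,
\begin{equation}\label{boot}
W(\beta)\le C_3\big(1+W(\beta)^{1/2}+t_0^{-2}W(\beta)^{3/2}\big),
\end{equation}
with $C_3$ independent of $\beta$, $t_0$ and $u$.

To prove this, take any of the functions $f$ above with $a\in V$, and pass to the variables $(\beta w,\beta\xi)$. Put $r=\beta t$ and $r_1=\beta t_0+1$. Write $W=W(\beta)$. For $r\ge r_1$, equations \eqref{poisson} and \eqref{interp} give
\[
|\Delta f|\le Cr^{-2}t_0^{-2}W^{3/2}e^{-\frac32(r-r_1)},\qquad|\del_rf|\le2C_0r^{-1}.
\]
Since $\Theta(t)\le(C_0W)^{1/2}e^{-\beta(t-t_0)/2}$, formula \eqref{phi} also gives $|f|\le CW^{1/2}r^{-1}$.

Let $\chi(r)$ be a cutoff which vanishes for $r\le r_1$ and equals $1$ for $r\ge r_1+1$. Then $\tilde f=r_1\chi f$ is smooth and bounded on $\R^4$, and
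\[
|\Delta\tilde f|\le Q\min(1,e^{-\frac32(r-r_1)}),\qquad Q=C\big(1+W^{1/2}+t_0^{-2}W^{3/2}\big).
\]
Because $m/\beta>1+\eps$, we also know that $\tilde f=\calO(e^{-(1+\eps)r})$. Apply Lemma~\ref{linear} with $x=\Re(\beta w)-r_1$ and $\kappa=\eps/3$. By rotational symmetry, $|\tilde f|\le CQe^{-(1+\kappa)(r-r_1)}$ for $r\ge r_1$. The interior gradient estimate then shows that for $r\ge r_1+2$,
\[
|\psi-\psi_\infty|=\tfrac12r|\del_rf|\le CQ\,\frac r{r_1}\,e^{-(1+\kappa)(r-r_1)}\le CQe^{-\beta(t-t_0)}.
\]
For $\beta t_0\le r\le r_1+2$ the final bound follows from $\Theta\le C_0$. Every point over $tV$ lies on one of these surfaces, so \eqref{boot} is proved.

Choose $W_*>C_0$ with $C_3(2+W_*^{1/2})<W_*$, and then $t_0$ with $t_0^2\ge W_*^{3/2}$. By \eqref{boot} the continuous function $W$ never takes the value $W_*$. Hence $W(\beta_*)<W_*$, and so
\[
\Theta(t)\le W_*e^{-(1-\eps)\beta_*t}\qquad\text{for }t\ge t_0/\eps .
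\]

Finally, \eqref{phi} says that $\eta=-2\int_1^\infty m_s^*dd^c\psi\,ds/s$, and $m_s^*$ multiplies norms of $2$-forms by at most $s^2$. By \eqref{interp}, over $tu$ we have
\[
|\eta|\le Ct^{-2}\int_1^\infty e^{-(1-\eps)^2\beta_*st}\,\frac{ds}s\le Ct^{-2}e^{-(1-\eps)^3mt},
\]
provided $\beta_*t\ge1$. If $\beta_*t\le1$, the same bound follows from Proposition~\ref{quad}.

If $M$ is finite, then $mt=(1-\eps)M(tu)$, and renaming $\eps$ gives Theorem~\ref{thmB}(ii). If $M\equiv\infty$, we may let $m\to\infty$, and find that $\eta=0$ wherever $d$ is large. Both metrics are real analytic and $\calM'$ is connected, so they would coincide on $\calM'$. This contradicts Proposition~\ref{sharp}(i). Thus $M$ is finite, and Corollary~\ref{lip} completes the proof. \qed

\section{The case of $\SL(2,\C)$}

Here $\calB'$ is the set of quadratic differentials $q$ with simple zeroes, and $m_s$ acts by $q\mapsto s^2q$. The metric $g_{\sK}(\dot q,\dot q)$ is a constant multiple of $\int_X|\dot q|^2/|q|$, see \cite[\S2.3]{msww}.

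\subsection{The exponent}
Let $\ell(q)$ be the length of the shortest saddle connection of the flat metric $|q|$.

\begin{corollary}
We have $M\ge4\ell$. Consequently $|g_{L^2}-g_{\sfl}|\le C_\eps d^{-2}e^{-(4-\eps)\ell}$ wherever $d\ge C_\eps$.
\end{corollary}

\begin{proof}
The main theorem of \cite{mo2} states that along the ray through any point of $\calM'$, the tensor $g_{L^2}-g_{\sfl}-g^{\mathrm{aux}}$ is $\calO(e^{-4bt})$ for every $b<\ell$. The auxiliary tensor $g^{\mathrm{aux}}$ vanishes on pairs of vertical vectors. On the other hand, by \eqref{bessel} and \eqref{Fmode}, $(F-T^{-1})/K_0(tM)$ converges along the ray to a nonzero matrix of trigonometric polynomials. Choose a point of the fiber where this matrix does not vanish. Then $M\ge4b$ for every $b<\ell$.
\end{proof}

\subsection{The energy on the Hitchin section}
On the Hitchin section the harmonic metric is diagonal. It is described by a function $h\ge0$ such that
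\begin{equation}\label{sinh}
\Delta h=8|q|\sinh2h\quad\text{off the zeroes of }q,\qquad h+\tfrac12\log|q|\ \text{is smooth},
\end{equation}
see \cite[\S4]{dn}. The function $\psi$ is then a constant multiple of $\calI(q)=\int|q|\sinh^2h$. We use the same notation for polynomial differentials on $\C$.

\begin{lemma}\label{local}
Let $q_j$ be differentials on $X$, or polynomial differentials of fixed positive degree on $\C$, with solutions $h_j\ge0$ of \eqref{sinh}. Suppose that their zeroes split into clusters whose mutual distances tend to infinity. Suppose also that, in suitable coordinates about the $i$th cluster, $q_j$ converges locally uniformly on $\C$ to a polynomial differential $P_i$, whose zeroes are the limits of that cluster. Then \eqref{sinh} has a unique solution $h\ge0$ for each $P_i$, and $\calI(q_j)\to\sum_i\calI(P_i)$. Moreover,
\[
\calI(\zeta^kd\zeta^2)=\frac{\pi k^2}{32(k+2)} .
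\]
\end{lemma}

\begin{proof}
Comparison on flat discs gives $h\le Ce^{-r}$ at flat distance $r\ge1$ from the zeroes, cf.\ \cite{mi,dn}. By the maximum principle, a nonnegative solution on $\C$ is therefore unique. The $r$-neighborhood of the zeroes has area $\calO(r^2)$, so the contribution of its complement to $\calI$ tends to zero as $r\to\infty$, uniformly in $j$.

Near a cluster, $v_j=h_j+\frac12\log|q_j|$ is subharmonic and bounded on large circles, hence bounded above. Also $0\le\Delta v_j\le4e^{2v_j}$. By Harnack's inequality and elliptic estimates, subsequences converge locally smoothly. The limit is the solution for $P_i$. This proves the convergence of $\calI(q_j)$.

For $\zeta^kd\zeta^2$ the solution is radial. With $r=|\zeta|$ it satisfies $(rh')'=8r^{k+1}\sinh2h$, and $rh'\to-k/2$ as $r\to0$. Multiplying by $rh'$ and integrating gives
\[
\frac{k^2}8=4(k+2)\int_0^\infty r^{k+1}(\cosh2h-1)\,dr ,
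\]
which is the stated formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}(ii)]
Choose $q_0$ with a double zero at $p$ and all other zeroes simple. Such a differential exists by Bertini's theorem, because $K_X^2(-2p)$ has no base points; in genus two we take $p$ to be a Weierstrass point. For $q$ near $q_0$, write
\[
q=\upsilon(z)\big((z-z_0)^2-b\big)dz^2
\]
near $p$, where $\upsilon\ne0$, and $\upsilon$, $z_0$, $b$ depend holomorphically on $q$. We may assume that $\upsilon(p)=1$ for $q=q_0$.

Near $q_0$ the discriminant is $\{b=0\}$. Since $\dot q(z_0)=-\upsilon(z_0)\,db(\dot q)+\calO(|b|\,\|\dot q\|)$, we have $db\ne0$, and
\[
g_{\sK}(\dot q,\dot q)\asymp\|\dot q\|^2+\log(1/|b|)\,|db(\dot q)|^2 .
\]
Here and below constants depend on $q_0$. It follows that $d\ge c|b|(\log1/|b|)^{1/2}$ near $q_0$.

Let $q_w$, for small $w\in\C$, be a holomorphic disc through $q_0$ with $b(q_w)=w$. Consider the rescaled discs $w\mapsto\calH(t^2q_{w/t})$. For $w$ in a compact subset of $\C^\times$ and $t\to\infty$, we have on them
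\[
d^2\ge c\log t,\qquad g_{\sfl}\le C\log t\,|dw|^2 .
\]

Suppose now that $d^2|\eta|\to0$ on the Hitchin section as $d\to\infty$. Then the pullback of $\eta$ to these discs tends to zero, locally uniformly on $\C^\times$. The same holds for their images under $m_2$. By \eqref{etaflow}, the uniformly bounded functions
\[
f_t(w)=\int_1^2\calI(s^2t^2q_{w/t})\,\frac{ds}s
\]
then satisfy $dd^cf_t\to0$ locally uniformly on $\C^\times$.

In the coordinate $\zeta=(st)^{1/2}(z-z_0)$, the differential $s^2t^2q_{w/t}$ converges to $(\zeta^2-sw)d\zeta^2$. About each of its other zeroes it converges, after rescaling, to $\zeta\,d\zeta^2$. By Lemma~\ref{local}, $f_t$ converges pointwise to a constant plus
\[
f(w)=\int_1^2\calI\big((\zeta^2-sw)d\zeta^2\big)\frac{ds}s .
\]
Thus $f$ is a bounded harmonic function on $\C^\times$, and hence is constant. But Lemma~\ref{local} also shows that $f\to\frac\pi{32}\log2$ as $w\to0$, and $f\to\frac\pi{48}\log2$ as $w\to\infty$. This contradiction proves the proposition.
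\end{proof}

\end{document}
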